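\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sd}{\mathsf d}
\newcommand{\db}{\bar\partial}
\newcommand{\hf}{\tfrac12}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
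\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\title[Harmonic spinors on monopole moduli spaces]{Harmonic spinors on monopole moduli spaces and S-duality with four flavors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Electric-magnetic duality predicts the $L^2$ kernels of certain Dirac operators on the moduli spaces of $\SU(2)$ monopoles, whose geometry at infinity is of many body type. The operators coupled to the index bundle govern the dyon spectrum of $\mathcal N=2$ gauge theory with massless quarks, and their kernels have been known only in magnetic charge at most two. We determine them in every charge and for any number of flavors: they are finite dimensional, chiral, and given by an explicit recursion. For four flavors this proves the S-duality conjecture of Seiberg and Witten for the dyon spectrum, as formulated by Sethi, Stern and Zaslow and by Gauntlett and Harvey. The result includes the bound states at threshold, where the operator is not Fredholm.
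\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

Much of the analysis of quasi-fibered boundary (QFB) metrics has been developed with one family of examples in view, the moduli spaces $M_k$ of $\SU(2)$ monopoles of charge $k$ on $\bbR^3$. A divergent sequence of centered monopoles breaks into clusters, so $M_k$ is modelled at infinity on products $M_{k_1}\times\dots\times M_{k_l}$. Fritzsch, Kottke and Singer \cite{FKS} announced a QFB compactification which records this, and Kottke and Rochon \cite{KR} showed that the class of QFB metrics is closed under products. A principal aim of this theory is to count the $L^2$ solutions of Dirac type equations on the centered moduli spaces, for which S-duality makes exact predictions.

There are two basic predictions. Sen's conjecture \cite{Sen} comes from $\mathcal N=4$ gauge theory and concerns harmonic forms; see \cite{SS,Hi00,FKS,KR2}. The other comes from the conjecture of Seiberg and Witten \cite{SW} that $\mathcal N=2$ gauge theory with four flavors has an $\mathrm{SL}(2,\bbZ)$ symmetry, acting on the flavor group $\Spin(8)$ by triality. Sethi, Stern and Zaslow \cite{SSZ} and Gauntlett and Harvey \cite{GH} turned this into a statement about harmonic spinors, which they checked for $k=2$ using the explicit Atiyah--Hitchin metric. Unlike harmonic forms, these spinors cannot be detected in de Rham cohomology, and as far as we know the statement has remained open for every $k\geq3$. We prove it here, as a case of a formula valid for any number of flavors.

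\medskip
To state the results, let $M_k^0\subset M_k$ be the space of strongly centered monopoles, a complete hyperk\"ahler manifold of dimension $4k-4$. Let $V$ be the complexification of the real rank $k$ \emph{index bundle} of Manton and Schroers \cite{MS}. Fix a number $N\geq0$ of flavors. The operator in question is the Dirac operator of $M_k^0$ coupled to
\[
 E=(\Lambda^\bullet V)^{\otimes N}=\bigoplus_{f\in\{0,\dots,k\}^N}E_f,\qquad E_f=\Lambda^{f_1}V\otimes\dots\otimes\Lambda^{f_N}V .
\]
As a Clifford module, $E$ carries an action of $\Spin(2N)$, in which $E_f$ has weight $\mathsf w=(f_i-k/2)_{i}$. Rotations of $\bbR^3$ give an action of $\SU(2)$. Changes of framing give an action of the $2k$-th roots of unity $t$, in which $-1$ fixes $M_k^0$ and acts on $V$ by $-1$.

A \emph{charge} is a triple $\gamma=(k,n,f)$, where the electric charge $n\in\bbZ$ has the parity of $|f|=\sum f_i$. Its \emph{slope} is $n/k$. We denote by $\cK_\gamma$ the space of $L^2$ harmonic $E_f$-valued spinors on $M_k^0$ on which $t$ acts by $t^n$.

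\begin{thm*}[Theorem~\ref{T:four}]
Let $N=4$. For all $k\geq1$ and $n\in\bbZ$, the representation $\bigoplus_f\cK_{k,n,f}$ of $\Spin(8)\times\SU(2)$ is as follows.
\begin{enumerate}
\item If $\gcd(k,n)=1$, it is $\mathbf 8_v\otimes\mathbf 1$, $\mathbf 8_s\otimes\mathbf 1$ or $\mathbf 8_c\otimes\mathbf 1$, according as $(k,n)$ is congruent to $(0,1)$, $(1,0)$ or $(1,1)$ modulo $2$.
\item If $\gcd(k,n)=2$, it is $\mathbf 1\otimes\mathbf 2$.
\item If $\gcd(k,n)>2$, it is zero.
\end{enumerate}
\end{thm*}

The first case gives the duals of the quarks, and the second those of the $W$ boson. For general $N$, put $(\tau)_m=\prod_{i=1}^m(1-\tau^i)$ and
\begin{equation}\label{E:A}
 \chi(\gamma)=k^2-\sum_{i=1}^Nf_i(k-f_i),\qquad
 A_\gamma(\tau)=\frac{\tau^{\chi(\gamma)/2}}{(\tau)_k(\tau)_{k-1}}\prod_{i=1}^N\frac{(\tau)_k}{(\tau)_{f_i}(\tau)_{k-f_i}} .
\end{equation}
Grade $\cK_\gamma$ by the spin about an axis, and let $\Omega_\gamma(\tau)$ be its character. Let $W_\gamma$ be a graded space with character $\Omega_\gamma\,\tau^{1/2}/(1-\tau)$. For each slope $\theta$, form the tensor product over all $\gamma$ of that slope of the symmetric algebra on $W_\gamma$ if $\chi(\gamma)$ is even, and the exterior algebra if $\chi(\gamma)$ is odd. Let $Z_\gamma(\tau)$ be the character of the part of this Fock space having total charge $\gamma$.

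\begin{thm*}[Theorem~\ref{T:main}]
For every $N$ the spaces $\cK_\gamma$ are finite dimensional, and
\begin{equation}\label{E:main}
 A_\gamma=\sum_{l\geq1}\ \sum_{\substack{\gamma_1+\dots+\gamma_l=\gamma\\ n_1/k_1<\dots<n_l/k_l}}\tau^{\frac12\sum_{a<b}(k_an_b-k_bn_a)}\,Z_{\gamma_1}\cdots Z_{\gamma_l}.
\end{equation}
\end{thm*}

\noindent We add a few comments.
\begin{itemize}
\item The right side of \eqref{E:main} is $\Omega_\gamma\tau^{1/2}/(1-\tau)$ plus terms involving only smaller magnetic charges. The formula therefore determines every $\cK_\gamma$ as a representation of $\SU(2)$.
\item For $N\leq3$ we obtain the weak coupling spectra predicted in \cite{SW}; see Corollary~\ref{C:few}.
\item When $\gamma$ is a sum of several charges of equal slope, the Dirac operator is not Fredholm. This occurs in cases (2) and (3) of the first theorem.
\item The proof does not assume that the metric is QFB. What we need about the ends of $M_k$ is derived below from Nahm's equations.
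\end{itemize}

The proof evaluates one index in two ways. We weight the Dolbeault complex of $E_f$ by $e^{\epsilon Q}$, where $Q$ is a quadrupole moment of the monopole. This twists $E_f$ by a real power of the hyperholomorphic line bundle of Haydys and Hitchin \cite{Hi13}. The complex becomes Fredholm in each weight of the rotations about the axis, and Witten's localization \cite{Wit} shows that its index is $\pm A_\gamma$. As $\epsilon\to0$, its cohomology separates into bound states, which line up along the axis in the order of their slopes. This gives the right side of \eqref{E:main}. The picture of collinear configurations is familiar in physics, for instance from \cite{MPS}.

The difficulty is to justify this limit when the clusters have no spectral gap. We use the known holomorphic factorizations of the space of rational maps, and show that they are asymptotically isometric. Since they preserve $\db$ exactly, an error of size $o(1)$ in the metrics does not affect the low energy limit, however small the energy scale. No expansion of the metric is needed.

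The paper is arranged as follows. In \S\ref{S:bkg} we recall Nahm's equations and describe low energy limits of Hilbert complexes. Uniform estimates for Nahm data are proved in \S\ref{S:est} and applied to products of moduli spaces in \S\ref{S:prod}. The low energy limit of $M_k$ is identified in \S\ref{S:low}, and \eqref{E:main} is proved in \S\ref{S:index}. In \S\ref{S:appl} we solve the recursion for $N\leq4$. Appendix~\ref{S:quad} contains an inequality for $Q$.

\section{Background}\label{S:bkg}

Matrices are given the Hilbert--Schmidt norm. We write points of $\bbR^3$ as $y=(x,z)\in\bbR\times\bbC$ and call the $x$ direction \emph{vertical}. For $0<s<1$ we put $\sigma(s)=\min(s,1-s)$.

\subsection{Nahm data}\label{S:nahm}

We use the description of $M_k$ by the Nahm transform \cite{Hi83,Don}, which is an isometry \cite{Nak}. A point of $M_k$ is given by Hermitian $k\times k$ matrices $X_1,X_2,X_3$ depending on $s\in(0,1)$, such that
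\[
 X_1'=-i[X_2,X_3]\ \text{ and cyclically},\qquad X_j(1-s)=X_j(s)^T .
\]
They are meromorphic at $0$, with $X_j=h_j/s+\text{scalar}+O(s)$, where the $h_j$ generate the irreducible representation of $\mathfrak{su}(2)$. In addition one chooses a unit eigenvector $v_0$ of $h_1$ for its top eigenvalue $(k-1)/2$, and divides by $\mathrm O(k)$. With $X=X_1$ and $\beta=X_2+iX_3$ the equations become
\begin{equation}\label{E:nahm}
 \beta'=[X,\beta],\qquad X'=\hf[\beta,\beta^*].
\end{equation}

Let $V$ be the space of solutions of $u'=Xu$, with the norms $|u|_s=|u(s)|$. It carries the symmetric form $B(u_1,u_2)=u_1(s)^Tu_2(1-s)$, with respect to which $|\cdot|_s$ and $|\cdot|_{1-s}$ are dual. We regard $\beta$ as a symmetric endomorphism of $V$. Let $v\in V$ be the solution asymptotic to $s^{(k-1)/2}v_0$. Donaldson \cite{Don} proved that $M_k$ is thereby identified with the set of isomorphism classes of quadruples $(V,B,\beta,v)$, with $B$ nondegenerate and $v$ cyclic. Equivalently, it is the space of degree $k$ rational maps
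\[
 p(z)/q(z)=B\bigl(v,(z-\beta)^{-1}v\bigr),\qquad q(z)=\det(z-\beta).
\]
We use this complex structure unless we say otherwise.

The spaces $V$ with the norms $|\cdot|_{1/2}$ form the index bundle. Its connection is the Chern connection, which is also the connection given by the Coulomb gauge. That it agrees with the $L^2$ connection on Dirac zero modes is the usual step in proving that the Nahm transform is an isometry \cite{BvB,Nak}.

By \eqref{E:nahm} and the Cauchy--Schwarz inequality, every nonzero $u\in V$ satisfies
\begin{equation}\label{E:convex}
 (|u|^2)''=4|Xu|^2+|\beta^*u|^2-|\beta u|^2,\qquad
 (\log|u|^2)''\geq\frac{2\langle X'u,u\rangle}{|u|^2}\geq-\frac{|\beta u|^2}{|u|^2}.
\end{equation}
This holds for any solution of \eqref{E:nahm}, so it also applies to linear maps between the spaces $V$ of two solutions.

A tangent vector $\dot m$ is represented by a variation $(\dot\beta,\dot v)$ with $(V,B)$ fixed. Let $\eta_0\in\End V$ take each $\beta^jv$, $0\leq j<k$, to its variation. Call a locally Lipschitz path $\eta:(0,1)\to\End V$ \emph{admissible} if $-\eta(1-s)$ is the $B$-transpose of $\eta(s)$, and if $|\eta-\eta_0|_s=O(s)$ and $|\eta'|_s=O(1)$ as $s\to0$. In a general gauge $\partial_s+T_0$, such a path gives the variation
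\[
 Y=(-\eta',\ \dot\beta-[\eta,\beta])
\]
of $(X-T_0,\beta)$. Changing the path adds a complex gauge transformation $\sd\zeta=(-\zeta',[\beta,\zeta])$. The \emph{harmonic} representative, which solves the linearized equations in Coulomb gauge, is the one orthogonal to all of these. The metric of $M_k$ is therefore
\begin{equation}\label{E:metric}
 |\dot m|^2=\min_\eta\int_0^1\bigl(|\eta'|_s^2+|\dot\beta-[\eta,\beta]|_s^2\bigr)\,ds .
\end{equation}
For the minimizing path, the variation of $|u|_s^2$ is $-2\operatorname{Re}\langle\eta(s)u,u\rangle_s$. In terms of matrices,
\begin{equation}\label{E:bochner}
 \sd^*\sd=-\partial_s^2+\textstyle\sum_j\ad(X_j)^2 .
\end{equation}

Let $\Delta=\det B(\beta^iv,\beta^jv)_{0\leq i,j<k}$, which is the resultant of $p$ and $q$ up to sign. Since $\tr X$ is constant,
\begin{equation}\label{E:det}
 |v\wedge\beta v\wedge\dots\wedge\beta^{k-1}v|_s^2=c_ke^{2s\tr X},\qquad |\Delta|=c_ke^{\tr X},
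\end{equation}
where $c_k>0$ depends only on $k$. We have $M_k^0=\{\tr\beta=0,\ \Delta=c_k\}$. The map
\begin{equation}\label{E:cover}
 \bbC^*\times\bbC\times M_k^0\to M_k,\qquad (t,z,(\beta,v))\mapsto(\beta+z,tv),
\end{equation}
is a covering of degree $2k$. With $t^2=e^{x+i\vartheta}$, the metric pulls back to the product of $k(dx^2+d\vartheta^2+|dz|^2)$ and the metric of $M_k^0$. The bundle $V$ pulls back from the last factor, and $(x,z)$ is the center of mass. The \emph{phase} action is $v\mapsto tv$ with $|t|=1$. Rotations about the vertical axis are the case $|\tau|=1$ of
\begin{equation}\label{E:rot}
 \tau\cdot(\beta,v)=(\tau\beta,\ \tau^{-(k-1)/2}v).
\end{equation}
Both actions lift to the bundle by the identity of $V$, and weights always refer to pullback. Let $\xi$ be the vector field generating \eqref{E:rot} for real $\tau$.

\subsection{The Dirac operators}

The parallel holomorphic volume form of $M_k^0$ identifies spinors with $(0,\bullet)$-forms, and the Dirac operator with a multiple of $D=\db+\db^*$. The volume form has rotation weight $k-1$, so a form of weight $j$ has spin $j+(k-1)/2$.

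The next result is the `no exotics' property conjectured for operators of this kind in \cite{MRV}. The proof is Hitchin's argument for harmonic forms \cite{Hi00}.

\begin{prop}\label{P:chiral}
The space $\cK_\gamma$ consists of forms of degree $(0,k-1)$.
\end{prop}
\begin{proof}
Let $\omega_\bbC$ be the holomorphic symplectic form. By rotation invariance the curvature of $E_f$ has type $(1,1)$ in every complex structure. Hence $\bar\omega_\bbC\wedge$ and its adjoint commute with $D^2$ \cite{Ver}. By completeness, the copy of $\mathfrak{sl}_2$ which they generate acts on $L^2$ harmonic forms.

We have $\bar\omega_\bbC=\db\alpha$ with $\alpha=\overline{\iota_\xi\omega_\bbC}$, and $\alpha$ has linear growth \cite[\S4.2]{Hi00}. If $u$ is $L^2$ and harmonic, then $\bar\omega_\bbC\wedge u$ is the $L^2$ limit of $\db(\varphi_R\alpha\wedge u)$, where $\varphi_R$ cuts off at distance $R$ with gradient $O(1/R)$. Being harmonic, it vanishes. Thus $\mathfrak{sl}_2$ acts trivially, which forces the degree to be $k-1$.
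\end{proof}

\subsection{Low energy limits}\label{S:limits}

All limits of sequences are taken along a fixed nonprincipal ultrafilter, and assertions about sequences are meant for almost all indices. Thus every sequence in a compact space converges. We often omit the index $\nu$.

Let $(H_\nu,d_\nu)$ be Hilbert complexes \cite{BL}, and let $D_\nu=d_\nu+d_\nu^*$. The ultraproduct of the $H_\nu$ is the Hilbert space of bounded sequences modulo null sequences. Let $\cH$ be the closure in it of the classes $[u_\nu]$ with $D_\nu u_\nu$ bounded, and let $\Pi$ be the projection onto $\cH$. Then $\Pi$ is the strong limit, as $\lambda\to\infty$, of the ultraproducts of $1_{[0,\lambda]}(D_\nu^2)$. On the ranges of these projections $d_\nu$ is uniformly bounded. It therefore induces a Hilbert complex $(\cH,d)$, the \emph{low energy limit}, and we put $D=d+d^*$. Letting $\lambda$ grow slowly with $\nu$ shows that the graph of $d$ consists of the pairs $(\Pi[u_\nu],\Pi[d_\nu u_\nu])$ for which both sequences are bounded. The same holds for $D$. We need four properties.

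\smallskip
(L1) \emph{Uniformly equivalent inner products on the $H_\nu$ give boundedly isomorphic limits. The isomorphism is unitary if the ratio of the inner products tends to $1$.}

To see this, let $\cZ$ be the closure of the classes $[u_\nu]$ with $d_\nu u_\nu$ bounded, and $\cB\subset\cZ$ the closure of the classes $[d_\nu w_\nu]$ with $w_\nu\to0$. Clearly $\cB\perp\cH$. If $d_\nu u_\nu$ is bounded and $\Pi[u_\nu]=0$, we may assume that the spectral support of $u_\nu$ tends to infinity. Then
\[
 u_\nu=d_\nu(d_\nu^*D_\nu^{-2}u_\nu)+d_\nu^*D_\nu^{-2}d_\nu u_\nu
\]
shows that $[u_\nu]\in\cB$. Hence $\cH=\cZ/\cB$ with the quotient norm. This quotient and its differential are defined without reference to adjoints.

\smallskip
Our complexes will be weighted Dolbeault complexes of complete manifolds, with $d_\nu=R_\nu\db$. There will be maps $\pi_\nu$ to a proper metric space $\cX$ with the following property: for Lipschitz $\varphi\in C_c(\cX)$, the function $\varphi\circ\pi_\nu$ is within $o(1)$ of a function with Lipschitz constant $C\operatorname{Lip}(\varphi)/R_\nu$. Multiplication by $\varphi\circ\pi_\nu$ then preserves $\cZ$ and $\cB$, so $C_0(\cX)$ acts on $\cH$. The closure of $C_0(\cX)\cH$ is the \emph{limit over $\cX$}. Using cutoffs of small gradient, we see that it reduces $D$ and that its compactly supported elements form a core. Applying (L1) to such elements gives the next property.

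\smallskip
(L2) \emph{The elements compactly supported in an open set $U\subset\cX$, and the action of $d$ and $d^*$ on them, depend only on the data over $U$ up to biholomorphisms of distortion $1+o(1)$. Multiplying the weights by factors which converge locally uniformly to a positive continuous function on $\cX$ multiplies the limiting inner product by that function.}

\smallskip
(L3) \emph{Suppose that for each of two sequences the operators $\varphi e^{-tD^2}$, with $\varphi\in C_c$ and $t>0$, are compact. Then the limit of the product over $\cX\times\cX'$ is the tensor product of the limits over $\cX$ and $\cX'$.}

Indeed, it is the closed span of the ranges of the ultraproducts of $\varphi e^{-tD_\nu^2}\otimes\varphi'e^{-tD_\nu'^2}$. Each factor is approximated in norm, uniformly in $\nu$, by operators of bounded rank.

\smallskip
(L4) \emph{If $D$ has compact resolvent on $\cH$, then $(H_\nu,d_\nu)$ and $(\cH,d)$ have the same Euler characteristic.}

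Indeed, if $\lambda>0$ is not an eigenvalue of $D^2$, the projections $1_{[0,\lambda]}(D_\nu^2)$ and $1_{[0,\lambda]}(D^2)$ have the same finite rank in each degree.

\section{Estimates for Nahm data}\label{S:est}

For $m\in M_k$ let $r^2=\sum_j|X_j(\hf)|^2$, and let $x_+$ and $x_-$ be the largest and smallest eigenvalues of $X(\hf)$. Let $\|z\|^2=\sum|z_i|^2$, where the $z_i$ are the eigenvalues of $\beta$. Constants in this section depend only on $k$.

\subsection{Uniform bounds}

\begin{lem}\label{L:max}
We have
\[
 x_--\frac{k-1}{2\sigma(s)}\leq X(s)\leq x_++\frac{k-1}{2\sigma(s)} .
\]
The minimizing path in \eqref{E:metric} for $\xi$ is uniformly bounded. So are the Lie derivatives along $\xi$ of the metrics of $M_k$ and $V$.
\end{lem}
\begin{proof}
Consider a Hermitian solution of
\begin{equation}\label{E:psi}
 \psi''=\textstyle\sum_j[X_j,[X_j,\psi]]+[\beta,\beta^*],
\end{equation}
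with eigenvalues $\lambda_1\geq\dots\geq\lambda_k$. We claim that the function
\[
 \Psi(s)=\max_{0\leq l\leq k}\bigl(\lambda_1+\dots+\lambda_l-\hf l(k-l)\bigr)
\]
is convex. Fix $s$ and a maximizing $l$. If $0<l<k$, comparison with $l\pm1$ gives $\lambda_l-\lambda_{l+1}\geq1$. Let $P$ be the projection onto the first $l$ eigenvectors. In an eigenbasis,
\[
 \tr P\psi''\geq\sum_{a\leq l<b}\bigl((\lambda_a-\lambda_b+1)|\beta_{ab}|^2+(\lambda_a-\lambda_b-1)|\beta_{ba}|^2\bigr)\geq0 .
\]
With $P$ held fixed, $\tr P\psi-\frac12l(k-l)$ touches $\Psi$ from below at $s$. This proves the claim. Note that $\Psi\leq0$ implies $\psi\leq(k-1)/2$.

The matrix $\psi=s(X-x_+)$ solves \eqref{E:psi}, and $\Psi$ vanishes at $0$ and at $\hf$. This gives the upper bound on $X$. The lower bound follows by a rotation.

For $\xi$ we have $\dot\beta=\beta$ and $\eta_0\beta^jv=(j-\frac{k-1}2)\beta^jv$. By \eqref{E:bochner}, the Euler--Lagrange equation says that the matrix $\psi$ of $-\eta$ solves \eqref{E:psi}. Its limits at the ends are $h_1$ and $-h_1^T$. Its skew-Hermitian part has convex squared norm and so vanishes. Again $\Psi\leq0$, and $\psi(1-s)=-\psi(s)^T$ gives the lower bound $\psi\geq-(k-1)/2$. Thus the flow of $\xi$ for time $t$ distorts every norm $|\cdot|_s$ by at most $e^{C|t|}$. It preserves the admissible paths of any tangent vector, so \eqref{E:metric} gives the same bound for the metric.
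\end{proof}

Let $w\in V^*$ be the last element of the basis dual to $v,\beta v,\dots,\beta^{k-1}v$. Put $\varpi(s)=s^{(k-1)/2}$ for $s\leq\hf$ and $\varpi(s)=(4-4s)^{-(k-1)/2}$ for $s\geq\hf$. By Lemma~\ref{L:max},
\begin{equation}\label{E:mono}
 \frac{e^{-sx_+}|u|_s}{\varpi(s)}\quad(u\in V)\qquad\text{and}\qquad\frac{e^{sx_-}|u|_s}{\varpi(s)}\quad(u\in V^*)\qquad\text{are nonincreasing.}
\end{equation}
In particular
\begin{equation}\label{E:vw}
 |v|_s\leq\varpi(s)e^{sx_+},\qquad |w|_s\leq C\varpi(s)e^{-sx_-} .
\end{equation}
Applying the lemma in other directions gives $|\beta|_s\leq C(r+1/\sigma)$. Together with \eqref{E:det}, this shows that for $s\leq\hf$ with $sr$ bounded,
\begin{equation}\label{E:frame}
 \bigl(s^{j-(k-1)/2}\beta^jv\bigr)_{0\leq j<k}\ \text{ is uniformly equivalent to an orthonormal basis for $|\cdot|_s$.}
\end{equation}

The next lemma is a one dimensional form of Simpson's main estimate \cite{Sim}. Put $\cN(s)=|\beta|_s^2-\|z\|^2\geq0$ and $c_0=(k^3-k)/6$.

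\begin{lem}\label{L:energy}
For $s\leq\hf$ we have
\[
 \cN\leq Cs^{-2},\qquad \int_s^{1/2}\textstyle\sum_j|X_j'|^2\leq Cs^{-3},\qquad |X_j(s)-X_j(\hf)|\leq C/s .
\]
\end{lem}
\begin{proof}
We may assume $k\geq2$. Henrici's inequality \cite{Hen} states that $|[\beta,\beta^*]|^2\geq2\cN^2/c_0$. By \eqref{E:nahm},
\begin{equation}\label{E:N}
 \cN''=4\textstyle\sum_j|X_j'|^2=|[\beta,\beta^*]|^2+4|\beta'|^2\geq2\cN^2/c_0+4|\beta'|^2 .
\end{equation}
Comparison with $C((s-a)^{-2}+(b-s)^{-2})$ on $[a,b]\subset(0,1)$ gives the first bound. Since $\cN$ is convex and symmetric about $\hf$, we get $0\leq-\cN'\leq Cs^{-3}$, which is the second. The third follows by applying Cauchy--Schwarz on dyadic intervals.
\end{proof}

\begin{lem}\label{L:size}
Let $\ell=1+\|z\|+\log^+\|p\|+\log^+|\Delta|^{-1}$, where $\|p\|$ is the norm of the coefficients of $p$. Then $C^{-1}\ell\leq1+r\leq C\ell$. In particular $r$ is proper. For $R\geq1$, any two points of $\{r\leq R\}$ are joined by a path in $\{r\leq CR\}$.
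\end{lem}
\begin{proof}
The numbers $B(\beta^iv,\beta^jv)$ are Laurent coefficients of $p/q$. Thus $\ell\leq C(1+r)$ follows from \eqref{E:vw} and \eqref{E:det}.

For the converse let $r\geq8$ and $s=1/r$. By \eqref{E:frame} and duality, the norms $|\cdot|_s$ and $|\cdot|_{1-s}$ differ by a factor of at most $r^Ce^{C\ell}$. Suppose that $x_+\geq|x_-|$, and take $u\in V$ such that $u(\frac18)$ is a top eigenvector of $X(\frac18)$. By \eqref{E:convex} and Lemma~\ref{L:energy}, $(\log|u|)'\geq x_+-C$ on $[\frac18,\frac78]$. Elsewhere $(\log|u|)'\geq-x_+-C/\sigma$. Integrating from $s$ to $1-s$ gives $x_+\leq C(\ell+\log r)$. If $|x_-|>x_+$, argue in the same way with a bottom eigenvector at $\frac78$. Since $|\beta|_{1/2}\leq\|z\|+C$, we conclude that $r\leq C\ell$.

Finally, join the two given pairs $(p,q)$ by a complex line, on which they have parameters $0$ and $1$. On this line $\Delta$ is a polynomial of bounded degree, and $|\Delta|\geq e^{-CR}$ at $0$ and $1$. Some circle about $0$ of radius between $2$ and $3$ stays a definite distance from all its zeros, so $|\Delta|\geq ce^{-CR}$ on that circle. By the maximum principle, $0$ and $1$ can be joined to the circle by paths satisfying the same bound. Along the resulting path $\ell\leq CR$.
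\end{proof}

\subsection{Positions and clusters}

Let $\cX_k=(\bbR^3)^k/S_k$, with the distance induced by the maximum over the $k$ factors. We write its points as sums $\sum[y_i]$.

A Hermitian triple with bounded commutators is within bounded distance of a commuting Hermitian triple. Indeed, let $L$ be the largest diameter of the three spectra. If $L$ is large, one spectrum has a gap of size $L/k$. In the corresponding splitting the off-diagonal blocks are $O(1/L)$, so the diagonal blocks again have bounded commutators, and we can induct on $k$. By Lemma~\ref{L:energy} there is therefore a commuting triple with
\begin{equation}\label{E:comm}
 |X_j(s)-\bar X_j|\leq C/\sigma(s).
\end{equation}
Let $\pi(m)\in\cX_k$ be its joint spectrum, chosen measurably.

The joint spectrum of a commuting Hermitian triple is a Lipschitz function of the triple, by the Hoffman--Wielandt argument. Hence $\pi$ is well defined, and equivariant under Euclidean motions, up to bounded errors. Its $z$ coordinates are the eigenvalues of $\beta$ up to bounded errors. Along a path of length one in $M_k$, the Nahm data in Coulomb gauge move by at most one in $L^2$, so $\pi$ moves by $O(1)$. For any sequence $R\to\infty$, the maps $\pi/R$ thus have the property required in \S\ref{S:limits}.

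\begin{defn}
A sequence of solutions of Nahm's equations \emph{decomposes} if the following holds after unitary gauge transformations with $g(1-s)=\bar g(s)$. There are points $y_a\in\bbR^3$ with mutual distances tending to infinity, such that in $L^2_{\rm loc}(0,1)$ we have $T_0\to0$, and $X_j-\bigoplus_a y_{a,j}$ converges to a direct sum of solutions indexed by $a$.

The sequence is \emph{regular} if two further conditions hold. Each summand has irreducible poles. Every bounded sequence of harmonic tangent vectors converges in $L^2(0,1)$ to a direct sum of harmonic tangent vectors of the summands.
\end{defn}

Both notions are invariant under Euclidean motions.

\begin{lem}\label{L:blocks}
Every sequence in $M_k$ decomposes.
\end{lem}
\begin{proof}
Group the points of $\pi(m)$ into clusters of bounded diameter. In \eqref{E:comm} we may then take $\bar X_j=\sum_ay_{a,j}\bar P_a$, with orthogonal projections $\bar P_a$ and $|y_a-y_b|\to\infty$. After a fixed rotation, $|z_a-z_b|\to\infty$ as well. The spectral projection $P_a\in\End V$ of $\beta$ for the eigenvalues near $z_a$ satisfies $P_a-\bar P_a\to0$, locally uniformly in $s$. By \eqref{E:convex},
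\[
 (|P_a|^2)''=4|[X,P_a]|^2+|[\beta^*,P_a]|^2 .
\]
Since $|P_a|^2$ tends to a constant, $P_a'$ and all $[X_j,P_a]$ tend to zero in $L^2_{\rm loc}$. The same is then true of the spectral projections $\Pi_a$ of $\sum_aa(P_a+P_a^*)$ which are close to $\bar P_a$.

Choose the gauge by parallel transport from $s=\hf$ so that the $\Pi_a$ become constant and $T_0$ is off-diagonal. Then $T_0$ and the off-diagonal blocks of the $X_j$ tend to zero. The identity $(\bar X_j-y_{a,j})\Pi_a\bar P_a=[\bar X_j,\Pi_a]\bar P_a$ bounds the diagonal blocks of $X_j-\bigoplus y_{a,j}$ in $L^2_{\rm loc}$. By Lemma~\ref{L:energy} their derivatives are bounded in $L^2_{\rm loc}$, up to terms tending to zero in $L^1_{\rm loc}$. They therefore converge locally uniformly, and the limits solve Nahm's equations.
\end{proof}

\section{Products of moduli spaces}\label{S:prod}

We now describe two ways of combining monopoles $m_a=(V_a,B_a,\beta_a,v_a)\in M_{k_a}$, $1\leq a\leq l$, into a monopole $\Phi(m_1,\dots,m_l)$ of charge $k=\sum k_a$. In both, $(V,B)=\bigoplus(V_a,B_a)$. We put $\beta^0=\bigoplus\beta_a$.

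\begin{defn}\label{D:charts}
The \emph{horizontal chart} is defined when the spectra of the $\beta_a$ lie in disjoint discs. On the $a$-th disc choose a square root $c_a$ of $\prod_{b\neq a}q_b$, and set
\[
 \beta=\beta^0,\qquad v=\textstyle\sum_ac_a(\beta_a)^{-1}v_a .
\]
The \emph{vertical chart} with parameter $R>0$ is defined on all of $M_{k_1}\times M_{k_2}$ by
\[
 \beta=\beta^0+R^{k/2}\bigl(v_2\otimes w_1+(v_2\otimes w_1)^t\bigr),\qquad v=R^{-k_2/2}v_1,
\]
where $t$ denotes the $B$-transpose.
\end{defn}

The first is the usual factorization $q=\prod q_a$, $p\equiv p_a\bmod q_a$; compare \cite{AH,Bie}. By the Chinese remainder theorem it is a bijection onto the monopoles with $k_a$ eigenvalues in the $a$-th disc. The second is, up to normalization, the composition law of Cazanave \cite{Caz}. In it the vectors $\beta^jv$ are related by a triangular matrix to the $\beta_1^iv_1$ and $\beta_2^iv_2$, so $v$ is cyclic. It is injective, because $V_1$ is the span of the first $k_1$ of these vectors and $V_2=V_1^\perp$. In both charts
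\begin{equation}\label{E:mult}
 \Delta=\pm\textstyle\prod_a\Delta_a .
\end{equation}

\begin{thm}\label{T:charts}
Let $R\to\infty$, let $l\geq2$, and let $m_a\in M_{k_a}$ be sequences with $r(m_a)=O(R)$. Suppose that either
\begin{enumerate}
\item the spectra of the $\beta_a/R$ lie in fixed disjoint closed discs, and $\Phi$ is the horizontal chart; or
\item $l=2$, $x_-(m_1)-x_+(m_2)\geq cR$ for some $c>0$, and $\Phi$ is the vertical chart with parameter $R$.
\end{enumerate}
Put $m=\Phi(m_1,\dots,m_l)$. Then $\pi(m)=\sum\pi(m_a)+O(1)$. The differential of $\Phi$ and the identification $V=\bigoplus V_a$ of index bundles both have distortion tending to $1$. Moreover, every sequence in $M_k$ is regular.
\end{thm}

Since the sequences are arbitrary, these conclusions hold uniformly on the regions described.

\begin{proof}
We use induction on $k$. The direct sum of the Nahm data of the $m_a$, which we call the \emph{model}, is then regular. We first treat the charts, showing along the way that $m$ is regular.

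\smallskip
\emph{Step 1: comparison of norms.} Write $\beta=\beta^0+\delta$. By \eqref{E:vw}, in the model norms,
\begin{equation}\label{E:delta}
 |\delta|_s\leq CRe^{-cR\sigma(s)}\qquad\text{for }\sigma(s)\geq1/R .
\end{equation}
For $s\in[1/R,2/R]$ we have $|\beta|_s\leq CR$ and $|v|_s\leq CR^{-(k-1)/2}$ in the model norms. In the horizontal case this follows from Cauchy's formula for $c_a(\beta_a)^{-1}$. Hence the vectors $e_j=R^{(k-1)/2-j}\beta^jv$, $0\leq j<k$, are bounded. By \eqref{E:det} and \eqref{E:mult}, they are uniformly equivalent to an orthonormal basis. Also $|B(e_i,e_j)|\leq e^{CR}$, so Lemma~\ref{L:size} gives $r(m)=O(R)$. By \eqref{E:frame}, the model norms and the true norms of $m$ are uniformly equivalent for these $s$. By duality the same holds at $1-s$.

Let $g$ be the identity of $V$, viewed as a map from the model to the true solution. By \eqref{E:convex}, $(\log|g|^2)''\geq-|\delta|_s^2$. By \eqref{E:delta}, the integral of $\sigma|\delta|_s^2$ over $[1/R,1-1/R]$ is bounded. Hence $g$ is uniformly bounded on this interval, and by duality so is $g^{-1}$.

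\smallskip
\emph{Step 2: the limit of $g$.} Decompose $m$ by Lemma~\ref{L:blocks}, with centers $y_a$, and let $y_b^0$ be the centers of the model. The blocks of $g$ are bounded. The expressions $g_{ab}'-(x_a-x_b^0)g_{ab}$ and $(z_a-z_b^0)g_{ab}$ are bounded in $L^2_{\rm loc}$. It follows that $g_{ab}\to0$ locally uniformly, unless $y_a-y_b^0$ is bounded. As $g^{-1}$ is bounded, the two sets of clusters match, with multiplicities. This proves the assertion about $\pi$.

We may now take $y_a=y_a^0$. Then $g$ converges locally uniformly to a block diagonal matrix. Each block $g_\infty$ intertwines $\partial_s-X$ and $\beta$ for the two limiting solutions, and $g_\infty^{\pm1}$ is bounded on $(0,1)$. The function $\log|\det g_\infty|$ is affine and vanishes at $\hf$. After translating the true block vertically, we may assume that $h=g_\infty^*g_\infty$ has determinant one. Let $\phi=\tr(h-1)\geq0$. By \eqref{E:convex},
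\[
 \phi''\geq c\,|[\beta^*,h]|^2 ,
\]
where $\beta$ belongs to the limiting model block. This block has irreducible poles, and a Hermitian matrix commuting with a regular nilpotent matrix is scalar. Thus $\phi''\geq c\phi/\sigma^2$ near both ends. A bounded nonnegative convex function with this property tends to zero at the ends, so $\phi=0$.

Undoing the translation, $g_\infty$ is a unitary matrix times $e^{\lambda(s-1/2)}$ with $\lambda\in\bbR$. The true blocks therefore have irreducible poles, and $g(\hf)$ is asymptotically unitary. The latter is the assertion about index bundles.

\smallskip
\emph{Step 3: tangent vectors.} Take a sequence of unit tangent vectors to $\prod M_{k_a}$, with block diagonal minimizing path $\eta$ and harmonic representative $Y$. By regularity $Y$ converges in $L^2$ to some $Y_\infty$. In particular $|Y|^2$ is uniformly integrable. For a tensor $S$ built from the data, write $\nabla S=\dot S-\eta(s)\cdot S$. Thus $Y=(-\eta',\nabla\beta^0)$.

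Put $I(s)=\int_0^s|\eta'|$. The derivative of $\nabla v_a$ in $s$ is $-\eta'v_a$. Integrating from $0$ and using \eqref{E:mono}, we find that $\nabla v_a$ satisfies the bound \eqref{E:vw} for $v_a$ with an extra factor $CI(s)$. The same holds for $\nabla w_a$. Hence
\[
 |\nabla\delta|_s\leq CRe^{-cRs}I(s)+Ce^{-cR}\qquad\text{for }1/R\leq s\leq\hf .
\]
Since $I(s)^2\leq s\int_0^s|Y|^2$, the $L^2$ norm of $\nabla\delta$ on this interval tends to zero.

Choose $s_1\in[1/R,2/R]$ with $|\nabla\beta^0|_{s_1}=o(R^{1/2})$. We also have $I(s_1)=o(R^{-1/2})$. Differentiating the formulas in Definition~\ref{D:charts} shows that $\nabla\beta/R$ and the $\nabla e_j$ are $o(R^{-1/2})$ at $s_1$. Let $\eta_0$ be the endomorphism associated with the image tangent vector, and let $\dot q_{(i)}$ be the variation of the coefficient of $z^{k-i}$ in $q$. We have shown that
\[
 |\eta_0-\eta(s_1)|_{s_1}=o(R^{-1/2}),\qquad \dot q_{(i)}=o(R^{i-1/2}).
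\]

Define an admissible path which equals $\eta_0$ on $(0,1/2R]$ and $\eta$ on $[s_1,\hf]$, and is linear in between. The endomorphism $\dot\beta-[\eta_0,\beta]$ kills $\beta^jv$ for $j<k-1$, and sends $\beta^{k-1}v$ to $-\sum_i\dot q_{(i)}\beta^{k-i}v$. By \eqref{E:frame}, its true norm is at most $C\sum_i|\dot q_{(i)}|s^{i-1}=o(R^{1/2})$ for $s\leq s_1$. So $(0,s_1)$ contributes $o(1)$ to the integral in \eqref{E:metric}. On $[s_1,1-s_1]$ the path gives the representative $g(Y+(0,\nabla\delta))g^{-1}$. By Steps 1 and 2 and dominated convergence, the whole representative $\tilde Y$ converges in $L^2$ to $Y_\infty$, once the limiting blocks are identified.

We claim that $\tilde Y$ is asymptotically harmonic. Let $\zeta$ be any sequence of infinitesimal gauge transformations of $m$, vanishing at the ends, with $\|\sd\zeta\|=1$. By \eqref{E:bochner} and Hardy's inequality, the covariant derivative of $\zeta$ and the quotient $\zeta/\sigma$ are bounded in $L^2$. The diagonal blocks of $\sd\zeta$ therefore converge weakly to $\sd\zeta_\infty$, for some block diagonal $\zeta_\infty$ with $\zeta_\infty/\sigma\in L^2$. Cutting off near the ends shows that $\sd\zeta_\infty\perp Y_\infty$. Hence $\langle\tilde Y,\sd\zeta\rangle\to0$, as claimed.

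Thus the harmonic representative of the image vector also converges to $Y_\infty$, and $d\Phi$ is asymptotically isometric. It is surjective since the dimensions agree, so $m$ is regular.

\smallskip
\emph{Step 4: arbitrary sequences.} Let $m$ be any sequence in $M_k$, translated to have center of mass zero. If $R=r(m)$ is bounded, then $m$ converges in $M_k$ and is regular. Otherwise rotate so that the limit of $\pi(m)/R$ does not lie on a vertical line. Then $m$ is the image of some $(m_a)$ under a horizontal chart. Since $p_a=p\bmod q_a$, Lemma~\ref{L:size} and \eqref{E:mult} give $r(m_a)=O(R)$. So $m$ is regular by Step 3.
\end{proof}

The argument of Step 4 shows in general that, in case (1), $r(m)=O(R)$ implies $r(m_a)=O(R)$. Horizontal charts therefore cover full neighborhoods in $\cX_k$ at the scale $R$. The corresponding statement for vertical charts is as follows.

\begin{prop}\label{P:vertical}
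Let $R\to\infty$, let $k=k_1+\dots+k_l$, and let $y_a=(x_a,0)$ be sequences with $(x_a-x_{a+1})/R\to+\infty$. Let $\cU_A\subset\prod M_{k_a}$ be the set where each $\pi(m_a)$ is within $AR$ of $k_a[y_a]$. There are injective holomorphic maps $\Phi:\prod M_{k_a}\to M_k$, covered by isomorphisms $V\cong\bigoplus V_a$, with the following properties for each fixed $A$.
\begin{enumerate}
\item The conclusions of Theorem~\ref{T:charts} hold on $\cU_A$, with the $O(1)$ independent of $A$.
\item $\Phi(\cU_{A+1})$ contains every $m$ such that $\pi(m)$ is within $AR$ of $\sum k_a[y_a]$.
\item Rotation weights $j_a$ and phase weights $n_a$ on the factors correspond to phase weight $\sum n_a$ and rotation weight $\sum j_a+\hf\sum_{a<b}(k_an_b-k_bn_a)$.
\end{enumerate}
\end{prop}
\begin{proof}
Split the set of $y_a$ at its largest gap, and continue in each part. Compose the vertical charts along the resulting binary tree, taking as parameter the diameter of the set being split. Vertical charts commute with translations, so Theorem~\ref{T:charts} applies at each step. It still applies if $A$ tends to infinity slowly enough. This gives (1).

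In a vertical chart, the rotation \eqref{E:rot} corresponds to the rotations of the two factors, followed by the phases $\tau^{-k_2/2}$ on $v_1$ and $\tau^{k_1/2}$ on $v_2$. This gives (3).

For (2), use a rotated complex structure in which the $y_a$ lie on a horizontal line, and compose horizontal charts along the same tree. This map preserves positions up to $O(1)$, and its image contains the region in question. Apply Lemma~\ref{L:size} in each factor. We find that $m$ is joined to a point of $\Phi(\cU_1)$ by a path along which $\pi$ stays within $O(R)$ of $\sum k_a[y_a]$. By (1), a lift of this path through $\Phi$ stays in a compact set on which $\Phi$ is a local diffeomorphism. The whole path therefore lifts, and its endpoint lies in $\cU_{A+1}$.
\end{proof}

\section{The low energy limit}\label{S:low}

Fix $\theta\in\bbQ$ and a sequence $R\to\infty$. Consider the $L^2$ Dolbeault complex of $E$ on $M_k$, with weight $|\Delta|^{-\theta}$ and differential $R\db$. Let $\cH_{k,\theta}$ be its limit over $\cX_k$ with respect to $\pi/R$. The weight amounts to a twist by a flat unitary line bundle along the circle in \eqref{E:cover}. So the Dirac operator is still invariant under all rotations.

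In terms of \eqref{E:cover}, a form of phase weight $n$ is $t^n$ times a form independent of $\vartheta$. Since $|t^n|^2|\Delta|^{-\theta}$ is a constant multiple of $e^{(n-k\theta)x}$, such forms satisfy
\begin{equation}\label{E:gap}
 \|Du\|\geq c\,|n-k\theta|\,\|u\|,
\end{equation}
and this holds for any real $\theta$. Only $n=k\theta$ survives in the limit. That part of the complex is the tensor product of a Dolbeault complex on $M_k^0$ with the flat complex
\[
 L^2(\bbR^3)\otimes\Lambda(d\bar t/\bar t,\ d\bar z),\qquad d=\frac{d\bar t}{\bar t}\,\partial_x+d\bar z\,\partial_{\bar z}.
\]
For a charge $\gamma$ of slope $\theta$, let $\cP_\gamma$ be the tensor product of this flat complex with $\cK_\gamma$. Dilation of $\bbR^3$ by $R$ gives an isometric embedding $\cP_\gamma\to\cH_{k,\theta}$ which intertwines the Dirac operators.

\begin{defn}\label{D:fock}
Consider an unordered collection $\gamma_1,\dots,\gamma_l$ of charges of slope $\theta$ with $\sum k_a=k$, listed so that equal charges are adjacent. Take the subcomplex of $\cP_{\gamma_1}\otimes\dots\otimes\cP_{\gamma_l}$ on which the exchange of two equal factors $\cP_{\gamma_a}$, with the Koszul sign, acts by $(-1)^{(k_a+1)|f_a|}$. Let $\cF_{k,\theta}$ be the direct sum of these subcomplexes. Functions on $\cX_k$ act on it through the map $(y_a)\mapsto\sum k_a[y_a]$.
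\end{defn}

\begin{thm}\label{T:low}
The spaces $\cK_\gamma$ are finite dimensional. There is a unitary isomorphism of Hilbert complexes $\cF_{k,\theta}\cong\cH_{k,\theta}$ which is linear over $C_0(\cX_k)$ and preserves the total $f$. Under it, any sequence of rotations about the vertical axis acts on $\cH_{k,\theta}$ as its limit acts on $\cF_{k,\theta}$.
\end{thm}
\begin{proof}
We use induction on $k$, for all sequences $R$ at once. The Dirac operator of $\cF_{k,\theta}$ is elliptic with constant coefficients. So the inductive hypothesis and Rellich's theorem allow us to use (L3) in smaller charges. Let $\cF'$ be the sum of the terms with $l\geq2$ in Definition~\ref{D:fock}.

\smallskip
\emph{Step 1: an embedding $\iota:\cF'\to\cH_{k,\theta}$.} Take an element of $\bigotimes\cP_{\gamma_a}$ supported near a point $(y_a)$ whose coordinates $z_a$ are distinct. It defines an element of the limit of $\prod M_{k_a}$. By Theorem~\ref{T:charts}, \eqref{E:mult} and (L2), the horizontal chart carries it isometrically into $\cH_{k,\theta}$, compatibly with $d$ and $d^*$. Here we identify $\Lambda^\bullet V$ with $\bigotimes\Lambda^\bullet V_a$ by the wedge product.

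Changing the sign of the root $c_a$ changes this element by $(-1)^{|f_a|}=(-1)^{n_a}$. We therefore multiply it by
\[
 \kappa=\prod_ac_a(z_a)^{n_a}\Big/\prod_{a<b}(z_a-z_b)^{n_ak_b},
\]
where $c_a(z_a)$ now denotes the corresponding square root of $\prod_{b\neq a}(z_a-z_b)^{k_b}$. Since $n_ak_b=n_bk_a$, we have $\kappa^2=\pm1$. So $\kappa$ is locally constant, and the product no longer depends on the roots. These local maps glue over the set where the $z_a$ are distinct, which has full measure.

Exchanging two adjacent equal charges changes the wedge product by $(-1)^{|f_a|}$ and $\kappa$ by $(-1)^{n_ak_a}$. The product of these is the sign in Definition~\ref{D:fock}. Different collections have orthogonal images: either they lie over different strata of $\cX_k$, or they lie in orthogonal summands of $E$ in the chart. After normalization we obtain an isometry $\iota$.

The locus where two $z_a$ coincide has codimension two. Smooth compactly supported sections vanishing near it are thus dense in $H^1$, and form a core. Hence $\iota$ intertwines the Dirac operators, and its image reduces $D$. The horizontal chart commutes exactly with \eqref{E:rot} when the roots are continued along the rotation. So $\iota$ is equivariant in the stated sense.

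\smallskip
\emph{Step 2: the complement $\cH'$ of $\iota\cF'$ is supported on the diagonal $\{k[y]\}$.} Near a configuration which does not lie on a vertical line, group the points by their $z$ coordinates. The horizontal chart, (L2), (L3) and induction identify $\cH_{k,\theta}$ locally with $\bigotimes\cF_{k_a,\theta}$. A composite of horizontal charts is again a horizontal chart. So this tensor product is locally spanned by elements in the image of $\iota$.

It follows that, away from vertical configurations, the spectral measure of $C_0(\cX_k)$ on $\cH_{k,\theta}$ is absolutely continuous on each stratum. A rotation by a right angle takes the vertical configurations outside the diagonal to a set of nonvertical configurations which is null in each stratum. By rotation invariance they carry no mass.

\smallskip
\emph{Step 3: an estimate on $M_k^0$.} Let $\rho\geq1$ be a Lipschitz function on $M_k^0$ within bounded distance of $r$. We consider forms on $M_k^0$ of electric charge $n=k\theta$. We claim that there is a constant $C_0$ such that, for each $\Lambda>1$ and all sufficiently large $R$,
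\begin{equation}\label{E:annulus}
 \|u\|\leq C_0\|\rho Du\|\qquad\text{if }\operatorname{supp}u\subset\{R<\rho<\Lambda R\}.
\end{equation}

In the limit, $\rho/R$ becomes the distance $\rho_\infty$ to the diagonal. For each term of $\cF'$ the diagonal has codimension $3l-3\geq3$, so Hardy's inequality gives $\|w/\rho_\infty\|\leq C_1\|Dw\|$. Since the range of $D$ is dense, duality gives $\|u\|\leq C_1\|\rho_\infty Du\|$ for compactly supported $u$ in the domain of $D$ in $\cF'$.

Suppose that \eqref{E:annulus} fails with $C_0=2C_1$ along a sequence $R\to\infty$. Multiply the offending unit vectors by $t^n$ and by a normalized bump function of the center of mass of width $LR$. This gives a unit vector $u\in\cH_{k,\theta}$, compactly supported away from the diagonal, with
\[
 \|\rho_\infty Du\|\leq C_0^{-1}+C\Lambda/L .
\]
By Step 2 it lies in $\iota\cF'$, which is a contradiction for large $L$.

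Now take a partition of unity $\sum\varphi_i^2=1$ by functions of $\log\rho$, subordinate to such annuli, with $\sum\rho^2|d\varphi_i|^2\leq C(\log\Lambda)^{-2}$. For large $\Lambda$ the commutator terms can be absorbed. Thus $\|u\|\leq C\|\rho Du\|$ for all $u$ compactly supported in some region $\{\rho>R_0\}$. For small $\delta>0$ we can also absorb the commutator with $\min(\rho/A,1)^\delta$, uniformly in $A$. Cutting off near $\rho=R_0$, we get
\begin{equation}\label{E:tail}
 \|u\|_{L^2(\rho\geq A)}\leq C\bigl(\|\rho Du\|+A^{-\delta}\|u\|\bigr)
\end{equation}
for all compactly supported $u$ and all $A\geq1$.

\smallskip
\emph{Step 4: the part on the diagonal.} Let $\varphi$ be a compactly supported cutoff equal to $1$ on $[0,1]$. For $u\in\cK_\gamma$, apply \eqref{E:tail} to $\varphi(\rho/R)u$ and let $R\to\infty$. This gives $\|u\|_{L^2(\rho\geq A)}\leq CA^{-\delta}\|u\|$. With elliptic regularity, the unit ball of $\cK_\gamma$ is compact, so $\cK_\gamma$ is finite dimensional.

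Let $[u_\nu]\in\cH'$ be compactly supported, with $R\|Du_\nu\|$ bounded. Apply \eqref{E:tail} on the slices $M_k^0$ to $\varphi(\rho/\epsilon R)u_\nu$, where $\epsilon>0$ is fixed. By Step 2, the mass of $u_\nu$ in $\{\rho\geq\epsilon R\}$ tends to zero. Hence
\[
 \lim_\nu\|u_\nu\|_{L^2(\rho\geq A)}\leq C(\epsilon+A^{-\delta}),
\]
and no mass escapes to infinity in $M_k^0$.

Let $D_0$ be the Dirac operator of $M_k^0$. By local compactness, $1_{\{\rho\leq A\}}1_{(0,\lambda]}(D_0^2)$ tends to zero in norm as $\lambda\to0$. Since $D_0u_\nu\to0$, the distance from $u_\nu$ to $\ker D_0$ tends to zero. Rellich's theorem in the center of mass now gives $[u_\nu]\in\bigoplus_f\cP_{k,k\theta,f}$. Such elements are dense in $\cH'$, so $\cH'$ is the sum of the terms with $l=1$.
\end{proof}

\section{The index}\label{S:index}

Define functions on $M_k$ by
\[
 Q=2|X|^2-|\beta|^2,\qquad \mu=2\int_0^{1/2}\bigl(|\beta|_s^2-c_0s^{-2}\bigr)\,ds .
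\]
By \eqref{E:nahm}, $Q$ does not depend on $s$. By \eqref{E:comm}, if $\pi(m)=\sum[(x_i,z_i)]$ then
\begin{equation}\label{E:Qpos}
 Q=\textstyle\sum_i(2x_i^2-|z_i|^2)+O(1+r).
\end{equation}
The function $\mu$ is a multiple of the moment map for the rotations \eqref{E:rot}, and $\operatorname{grad}\mu=2\xi$ \cite[\S4.2]{Hi00}. From now on $\rho$ is the value of $r$ on the centered monopole. In Appendix~\ref{S:quad} we prove that
\begin{equation}\label{E:proper}
 -\xi Q\geq|\xi|^2+c\rho-C,\qquad \|z\|^2\leq\tfrac54|\xi|^2+C .
\end{equation}

Fix a charge $\gamma=(k,n,f)$ and $j\in\hf\bbZ$, on which constants may now depend. For $0<\epsilon\leq1$ and $T\geq0$, take the $L^2$ Dolbeault complex of $E_f$ on $M_k$ with weight $e^{\epsilon Q-T\mu}$. Let $\cC(\epsilon,T)$ be its subcomplex of phase weight $n$ and rotation weight $j$.

By \eqref{E:cover}, this complex is a tensor product. The factor coming from $\bbC^*$ is the de Rham complex of $\bbR$ with weight $e^{nx+2k\epsilon x^2}$. This is a harmonic oscillator of width $\epsilon^{-1/2}$ centered at $-n/4k\epsilon$, and its cohomology is $\bbC$ in degree one. The other factor lives on $M'=\bbC\times M_k^0$.

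\begin{lem}\label{L:confine}
Every $u$ in the domain of $D$, in $\cC(\epsilon,T)$ or in its factor on $M'$, satisfies
\[
 \int\bigl((\epsilon+T)|\xi|^2+\epsilon\rho\bigr)|u|^2\leq C\bigl(\|u\|^2+(\epsilon+T)^{-1}\|Du\|^2\bigr),
\]
where all integrals are weighted. In particular $D$ has compact resolvent.
\end{lem}
\begin{proof}
By completeness we may take $u$ smooth and compactly supported. Since $u$ has rotation weight $j$, Cartan's formula gives
\[
 \mathcal L_\xi u=ju+2(\db\,\iota_{\xi^{0,1}}+\iota_{\xi^{0,1}}\db)u .
\]
Put $\phi=T\mu-\epsilon Q$. Differentiate the norm of the pullback of $u$ along the flow, and change variables. By Lemma~\ref{L:max},
\[
 2\operatorname{Re}\langle\mathcal L_\xi u,u\rangle=\int\bigl(\xi\phi+O(1)\bigr)|u|^2 .
\]
Hence $\int(\xi\phi)|u|^2\leq C\|u\|^2+C\||\xi|u\|\,\|Du\|$. By \eqref{E:proper}, $\xi\phi\geq(\epsilon+T)|\xi|^2+c\epsilon\rho-C$, and the inequality follows by Cauchy--Schwarz. The function $|\xi|^2+\rho$ is proper on $M'$, which gives compactness.
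\end{proof}

\begin{prop}\label{P:loc}
The Euler characteristic of $\cC(\epsilon,T)$ is $(-1)^k$ times the coefficient of $\tau^{j+k/2}$ in $A_\gamma$.
\end{prop}
\begin{proof}
We work on $M'$. If $T_\nu\to T<\infty$, Lemma~\ref{L:confine} and Rellich's theorem show that the low energy limit is the complex with parameter $T$. By (L4), the Euler characteristic is independent of $T$.

Now let $T\to\infty$, with differential $T^{-1/2}\db$. By Lemma~\ref{L:confine}, the low energy limit concentrates within $O(T^{-1/2})$ of the zeros of $\xi$. The action \eqref{E:rot} takes $p(z)$ to $p(z/\tau)$ and $q(z)$ to $\tau^kq(z/\tau)$. So the zeros are the $k$ points of $M'$ at which $q=z^k$ and $p$ is constant. They form one orbit of the $2k$-th roots of unity, with stabilizer $\pm1$. In electric charge $n$ they therefore contribute as a single point.

At such a point there are holomorphic coordinates $\zeta_i$ with weights $w_i$ equal to
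\[
 1,\dots,k,\qquad -1,\dots,-(k-1).
\]
The frame $\beta^iv$ of $V$ has weights $i-(k-1)/2$. After rescaling, the limit is the flat Dolbeault complex with weight $\exp(-\sum w_i|\zeta_i|^2)$. A coordinate of weight $w>0$ contributes the classes $\zeta^i$, with character $1/(1-\tau^w)$. A coordinate of weight $-w<0$ contributes the classes $e^{-w|\zeta|^2}\bar\zeta^id\bar\zeta$, with character $\tau^w/(1-\tau^w)$.

Including the factor from $\bbC^*$, the cohomology lies in degree $k$. Its character is
\[
 \frac{\tau^{k(k-1)/2}}{(\tau)_k(\tau)_{k-1}}\prod_i\frac{\tau^{-f_i(k-f_i)/2}\,(\tau)_k}{(\tau)_{f_i}(\tau)_{k-f_i}}=\tau^{-k/2}A_\gamma .
\]
The result follows from (L4).
\end{proof}

\begin{thm}\label{T:main}
The spaces $\cK_\gamma$ are finite dimensional, and their characters satisfy \eqref{E:main}.
\end{thm}
\begin{proof}
Finite dimensionality is part of Theorem~\ref{T:low}. Let $R\to\infty$ and $\epsilon=R^{-2}$. Let $\cH$ be the low energy limit of the whole Dolbeault complex of $E$, with weight $e^{\epsilon Q}$ and differential $R\db$. Let $\cH^{\gamma,j}\subset\cH$ be the limit of $\cC(\epsilon,0)$.

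\smallskip
\emph{Step 1: local limits.} Consider a sequence $y=\sum_{a=1}^lk_a[(x_a,0)]$ with $x_a=O(R^2)$ and $(x_a-x_{a+1})/R\to\infty$. Let $\cH[y]$ be the closure of the elements of $\cH$ supported where $\pi$ is within $O(R)$ of $y$. It is a limit over $\prod\cX_{k_a}$ in the sense of \S\ref{S:limits}, so it reduces $D$.

Use the chart of Proposition~\ref{P:vertical}, and translate the $a$-th factor by $-x_a$. By \eqref{E:Qpos} and \eqref{E:det}, the weight becomes uniformly equivalent to a constant multiple of
\[
 \prod_a|\Delta_a|^{-\theta_a}e^{\epsilon Q(m_a)},\qquad\theta_a=-4\epsilon x_a .
\]
The factors $e^{\epsilon Q(m_a)}$ converge locally uniformly to the function $\exp\sum(2x_i^2-|z_i|^2)$ on $\cX_{k_a}$.

If $R\dist(k_a\theta_a,\bbZ)\to\infty$ for some $a$, then \eqref{E:gap} gives $\cH[y]=0$. Otherwise we can move the $x_a$ by $O(R)$ so that $\theta_a=n_a/k_a$, with fixed integers $n_a$. We call such a $y$ \emph{resonant}. Its slopes satisfy $\theta_1<\dots<\theta_l$. By (L1)--(L3) and Theorem~\ref{T:low}, $\cH[y]$ is then boundedly isomorphic to
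\begin{equation}\label{E:local}
 \cF_{k_1,\theta_1}\otimes\dots\otimes\cF_{k_l,\theta_l},\qquad\text{with weight }\exp\textstyle\sum(2x_i^2-|z_i|^2).
\end{equation}
Phases and rotations act as in Proposition~\ref{P:vertical}(3). Sequences of group elements act through their limits, so averaging over the group commutes with passing to the limit. Thus $\cH^{\gamma,j}\cap\cH[y]$ is the part of \eqref{E:local} of total charge $\gamma$ and rotation weight $j$.

\smallskip
\emph{Step 2: $\cH^{\gamma,j}$ lies in the sum of the resonant $\cH[y]$.} Take an element of $\cH^{\gamma,j}$ in the domain of $D$. Subtract its components in the resonant $\cH[y]$, and suppose that the remainder $[u_\nu]$ is nonzero. By Lemma~\ref{L:confine}, \eqref{E:proper} and the oscillator estimate for the center of mass, its mass outside the region
\[
 \{|z_i|\leq AR,\ |x_i|\leq AR^2\text{ for all }i\}
\]
tends to zero as $A\to\infty$. So we may cut it off to such a region and keep it nonzero.

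Only finitely many resonant $y$ meet this region. We may also cut $u_\nu$ off within $A_\nu R$ of them, where $A_\nu\to\infty$ slowly, without changing its class. Now take a partition of unity $\sum\varphi_i^2=1$ at the scale $R$, with $\sum|d\varphi_i|^2\leq CR^{-2}$. For each $\nu$, some nonzero $\varphi_iu_\nu$ satisfies $R\|D(\varphi_iu_\nu)\|\leq C\|\varphi_iu_\nu\|$. Normalizing gives a nonzero element of $\cH[y]$, for a $y$ which is not within $O(R)$ of any resonant sequence. This contradicts Step 1.

\smallskip
\emph{Step 3: Euler characteristics.} In each rotation weight, the complex \eqref{E:local} is a harmonic oscillator complex and has compact resolvent. This property is preserved by bounded isomorphisms of Hilbert complexes. Lemma~\ref{L:confine} shows that $D^2\geq c(\theta_l-\theta_1)-C$ on $\cH^{\gamma,j}\cap\cH[y]$. Since $\sum n_a=n$ is fixed, only finitely many $y$ contribute below any given eigenvalue. So $D$ has compact resolvent on $\cH^{\gamma,j}$, and (L4) applies.

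With the weight in \eqref{E:local}, the flat factor of $\cP_{\gamma'}$, where $\gamma'=(k',n',f')$, has cohomology in degree one. It has one class for each monomial $z^i$, $i\geq0$. By Proposition~\ref{P:chiral}, the cohomology of $\cP_{\gamma'}$ lies in degree $k'$. Graded by rotation weight plus $k'/2$, it has character $\Omega_{\gamma'}\tau^{1/2}/(1-\tau)$, so it is $W_{\gamma'}$.

Combining the Koszul sign with Definition~\ref{D:fock}, the cohomology classes for equal charges $\gamma'$ are symmetric or antisymmetric according to the parity of
\[
 k'+(k'+1)|f'|\equiv\chi(\gamma')\pmod 2 .
\]
The part of $\cF_{k_a,\theta_a}$ of total charge $\gamma_a$ therefore has weighted cohomology in degree $k_a$, with character $Z_{\gamma_a}$. By Proposition~\ref{P:vertical}(3), the Euler characteristic of $\cH^{\gamma,j}$ is $(-1)^k$ times the coefficient of $\tau^{j+k/2}$ on the right side of \eqref{E:main}. Comparison with Proposition~\ref{P:loc} completes the proof.
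\end{proof}

\section{Relation to duality and to parabolic bundles}\label{S:appl}

\subsection{At most four flavors}

Let $N=4$, and describe a charge by $(k,n,\mathsf w)$ with $\mathsf w=(f_i-k/2)_i$. Then $\chi(\gamma)=|\mathsf w|^2$ and $n\equiv\sum\mathsf w_i\pmod2$. If $\chi(\gamma)=0$, then $k$ and $n$ are even. If $\chi(\gamma)=1$, there are two possibilities:
\begin{itemize}
\item $k$ is even, $n$ is odd, and $\mathsf w$ is one of the eight weights of $\mathbf 8_v$;
\item $k$ is odd and $\mathsf w=(\pm\hf,\pm\hf,\pm\hf,\pm\hf)$, where the number of minus signs has the parity of $n$. These are the weights of $\mathbf 8_s$ for $n$ even, and of $\mathbf 8_c$ for $n$ odd.
\end{itemize}
The first theorem of the introduction is thus equivalent to the following.

\begin{thm}\label{T:four}
Let $N=4$ and $g=\gcd(k,n)$. Then
\[
 \Omega_\gamma=\begin{cases}1&\text{if $|\mathsf w|=1$ and $g=1$,}\\ \tau^{-1/2}+\tau^{1/2}&\text{if $\mathsf w=0$ and $g=2$,}\\ 0&\text{otherwise.}\end{cases}
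\]
\end{thm}
\begin{proof}
All terms of \eqref{E:main} have nonnegative coefficients, and $\tau^{-\chi/2}A_\gamma$ is a power series in $\tau$ with constant term $1$. So the spins occurring in $\cK_\gamma$ lie in $(\chi-1)/2+\bbZ_{\geq0}$, and the spin $(\chi-1)/2$ has multiplicity at most one. Since $\cK_\gamma$ is a representation of $\SU(2)$, it vanishes if $\chi\geq2$. It is $0$ or $\mathbf 1$ if $\chi=1$, and $0$ or $\mathbf 2$ if $\chi=0$.

In the last two cases, $\cK_\gamma\neq0$ exactly when no product of two or more of the spaces $W_{\gamma'}$ contributes to the coefficient of $\tau^{\chi/2}$ in \eqref{E:main}. We decide this by induction on $k$. In smaller charges, a nonzero $W_{\gamma'}$ is of one of two kinds. Either $|\mathsf w'|=1$ and its lowest degree is $\hf$, or $\mathsf w'=0$, its lowest degree is $0$, and it enters through a symmetric algebra. Terms with more than one slope carry an additional positive power of $\tau$.

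Suppose $\chi=1$, so that $g$ is odd. If $g\geq3$, take one lowest vector of charge $(k/g,n/g,\mathsf w)$ and $(g-1)/2$ lowest vectors of charge $(2k/g,2n/g,0)$. Their product has charge $\gamma$ and degree $\hf$, so $\cK_\gamma=0$. If $g=1$, every product involves more than one slope and at least one factor with $\mathsf w'\neq0$. Its degree exceeds $\hf$, so $\cK_\gamma\neq0$.

Suppose $\chi=0$, so that $g$ is even. A product of degree $0$ must consist of lowest vectors with $\mathsf w'=0$ and a single slope, hence of $g/2$ vectors of charge $(2k/g,2n/g,0)$. Such a product with at least two factors exists exactly when $g\geq4$.
\end{proof}

\begin{cor}\label{C:few}
Let $k\geq2$. If $N\leq2$, all the $\cK_\gamma$ vanish. If $N=3$, they vanish except when $k=2$, $f=(1,1,1)$ and $n$ is odd, in which case $\cK_\gamma$ is one dimensional.
\end{cor}
\begin{proof}
These are the cases of Theorem~\ref{T:four} in which $f_i=0$ for $i>N$. Then $\mathsf w_i=-k/2$ for $i>N$.
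\end{proof}

\subsection{Charge two}

Formula \eqref{E:main} can be compared with the direct calculations of \cite{SSZ,GH}. For $k=2$ and $f=(1,1,1)$ it reads
\[
 \frac{\tau^{1/2}(1+\tau)^2}{(1-\tau)^3}=\frac{\Omega_\gamma\tau^{1/2}}{1-\tau}+\frac{4\tau^{3/2}}{(1-\tau)^3},
\]
which gives $\Omega_\gamma=1$. For $f=(1,1,1,1)$ it reads
\[
 \frac{(1+\tau)^3}{(1-\tau)^3}=\frac{\Omega_\gamma\tau^{1/2}}{1-\tau}+\frac{4\tau}{(1-\tau)^2}+\frac{8\tau^2}{(1-\tau)^3},
\]
where the middle term counts pairs of equal slope. This gives $\Omega_\gamma=\tau^{-1/2}+\tau^{1/2}$. Both results agree with those papers.

\subsection{Parabolic bundles}

We end with an interpretation which was not used above. Consider rank $k$ bundles on $\mathbb P^1$ of degree $(n-|f|)/2$, with an $f_i$-dimensional subspace of the fiber at the $i$-th of $N$ marked points. The Poincar\'e series of their moduli stack is $\tau^{-\chi/2}A_\gamma$. For parabolic weights $\hf$, formula \eqref{E:main} has the form of the Harder--Narasimhan recursion for this stack \cite{Nit}, with $Z_\gamma$ in the role of the semistable part. The passage from $Z_\gamma$ to $\Omega_\gamma$ is the one by which Kontsevich and Soibelman \cite{KS} define refined Donaldson--Thomas invariants. In this sense Theorem~\ref{T:main} realizes those invariants by spaces of harmonic spinors.

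\appendix
\section{The quadrupole inequality}\label{S:quad}

Here we prove \eqref{E:proper}. For $k=1$ we have $Q=2x^2-|z|^2$ and $\mu=|\xi|^2=|z|^2$, and the inequalities are immediate. So let $k\geq2$.

\begin{lem}\label{L:mu}
There are constants $c,C>0$ such that $\mu\leq\|z\|^2+C\|z\|-c\rho+C$.
\end{lem}
\begin{proof}
The difference $\mu-\|z\|^2$ is invariant under translations, so we may assume that the monopole is centered. Put $G=|\beta|_s^2=\cN+\|z\|^2$ and $\phi=\log(s^2G/c_0)$, so that $\phi=O(s^2)$ at $0$. By \eqref{E:N} and the inequality $G'^2\leq4G|\beta'|^2$,
\begin{equation}\label{E:logG}
 (\log G)''\geq\frac{2\cN^2}{c_0G}\geq\frac2{c_0}\bigl(G-2\|z\|^2\bigr).
\end{equation}
Integrating over $(0,a)$, for any $a\leq\hf$, gives
\begin{equation}\label{E:mubound}
 \mu-\|z\|^2\leq c_0\phi'(a)+4a\|z\|^2+2\int_a^{1/2}\bigl(\cN-c_0s^{-2}\bigr)\,ds .
\end{equation}

We also need a lower bound on $G$. The function $F=\sum|X_j|^2=\frac32G+\hf Q$ satisfies $F''=6\sum|X_j'|^2\geq\frac32F'^2/F$. So $F^{-1/2}$ is concave. Comparing it with its tangent at $0$ gives $s^2F\geq\frac32c_0$, that is,
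\begin{equation}\label{E:Glower}
 G\geq c_0s^{-2}-Q/3 .
\end{equation}

If the lemma fails, there is a sequence with $\mu-\|z\|^2>\nu(1+\|z\|)-r/\nu$. By properness $r\to\infty$. By Lemma~\ref{L:max}, the rescaled solutions $r^{-1}X_j(s/r)$ converge smoothly to a solution on $(0,\infty)$, whose data we mark with a tilde. Take $a=b/r$ in \eqref{E:mubound}. Lemma~\ref{L:energy} and dominated convergence give
\begin{equation}\label{E:mulimit}
 0\leq\lim\frac{\mu-\|z\|^2}r\leq c_0\tilde\phi'(b)+4b\|\tilde z\|^2+2\int_b^\infty\bigl(\tilde\cN-c_0s^{-2}\bigr)\,ds
\end{equation}
whenever $\tilde G(b)>0$. Such $b$ exist by \eqref{E:Glower}, so the limit is finite. By the choice of the sequence, this forces $\|z\|/r\to0$. Hence $\tilde\beta$ is nilpotent and $\tilde\cN=\tilde G$. Since $|\beta|_{1/2}^2\leq\|z\|^2+C$, we also get $\tilde Q=2$.

Now $(\log\tilde G)''\geq2\tilde G/c_0$ wherever $\tilde G>0$. Comparison with the solutions $c_0\lambda^2/\sin^2\lambda(s-a)$, as in Ahlfors' lemma, gives $s^2\tilde G\leq c_0$. By \eqref{E:Glower}, $s^2\tilde G\to c_0$ as $s\to0$. If $s^2\tilde G$ is not constant, there is a $b$ with $\tilde G(b)>0$ and $\tilde\phi'(b)<0$. This contradicts \eqref{E:mulimit}.

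So $\tilde G=c_0/s^2$, and equality holds in \eqref{E:logG}. Then $\tilde\beta'=-\tilde\beta/s$, so $\tilde\beta=e/s$ for a constant matrix $e$. By \eqref{E:frame}, $e$ has a cyclic vector, so it is regular nilpotent. By \eqref{E:nahm}, $\tilde X=h/s+X_\infty$, where $h=-\hf[e,e^*]$ and $X_\infty$ is a constant traceless Hermitian matrix commuting with $e$. Thus $X_\infty=0$. The constant $\tilde Q$ is then $O(s^{-2})$ as $s\to\infty$, which contradicts $\tilde Q=2$.
\end{proof}

\begin{proof}[Proof of \eqref{E:proper}]
Let $\eta$ be the minimizing path for $\xi$, which is bounded by Lemma~\ref{L:max}. In an orthonormal basis in which $\beta$ is triangular, the diagonal of $[\eta,\beta]$ is $O(\cN^{1/2})$. Hence
\[
 |\beta-[\eta,\beta]|_s\geq\|z\|-C/\sigma(s).
\]
Integrating over $\sigma\geq\frac1{20}$ in \eqref{E:metric} gives the second inequality in \eqref{E:proper}.

Let $\mu_2$ and $\mu_3$ be the analogues of $\mu$ for the other two axes. Then $K=\mu_2+\mu_3$ equals $Q+2\mu$, so it is invariant under rotations about the vertical axis. The moment map of a circle action which fixes one complex structure and rotates the other two is a K\"ahler potential for each of those two \cite[\S3E]{HKLR}. Thus $K$ is a universal multiple of a K\"ahler potential for our complex structure. Consequently $\xi K$ is a universal multiple of $\mu$, up to an additive constant. The case $k=1$, where $K=2x^2+|z|^2$, shows that $\xi K=2\mu+\text{const}$. Since $\xi\mu=2|\xi|^2$, we obtain
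\[
 -\xi Q=4|\xi|^2-2\mu+\text{const}.
\]
The first inequality in \eqref{E:proper} now follows from the second and Lemma~\ref{L:mu}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} M.~Atiyah and N.~Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem{Bie} R.~Bielawski, \emph{Monopoles and clusters}, Comm. Math. Phys. \textbf{284} (2008), 675--712.

\bibitem{BvB} P.~Braam and P.~van Baal, \emph{Nahm's transformation for instantons}, Comm. Math. Phys. \textbf{122} (1989), 267--280.

\bibitem{BL} J.~Br\"uning and M.~Lesch, \emph{Hilbert complexes}, J. Funct. Anal. \textbf{108} (1992), 88--132.

\bibitem{Caz} C.~Cazanave, \emph{Algebraic homotopy classes of rational functions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{45} (2012), 511--534.

\bibitem{Don} S.~Donaldson, \emph{Nahm's equations and the classification of monopoles}, Comm. Math. Phys. \textbf{96} (1984), 387--407.

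\bibitem{FKS} K.~Fritzsch, C.~Kottke, and M.~Singer, \emph{Monopoles and the Sen conjecture: Part I}, arXiv:1811.00601.

\bibitem{GH} J.~Gauntlett and J.~Harvey, \emph{S-duality and the dyon spectrum in $N=2$ super Yang--Mills theory}, Nuclear Phys. B \textbf{463} (1996), 287--314.

\bibitem{Hen} P.~Henrici, \emph{Bounds for iterates, inverses, spectral variation and fields of values of non-normal matrices}, Numer. Math. \textbf{4} (1962), 24--40.

\bibitem{Hi83} N.~Hitchin, \emph{On the construction of monopoles}, Comm. Math. Phys. \textbf{89} (1983), 145--190.

\bibitem{Hi00} N.~Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. \textbf{211} (2000), 153--165.

\bibitem{Hi13} N.~Hitchin, \emph{On the hyperk\"ahler/quaternion K\"ahler correspondence}, Comm. Math. Phys. \textbf{324} (2013), 77--106.

\bibitem{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om, and M.~Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. \textbf{108} (1987), 535--589.

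\bibitem{KS} M.~Kontsevich and Y.~Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. \textbf{5} (2011), 231--352.

\bibitem{KR2} C.~Kottke and F.~Rochon, \emph{$L^2$-cohomology of quasi-fibered boundary metrics}, arXiv:2103.16655.

\bibitem{KR} C.~Kottke and F.~Rochon, \emph{Products of manifolds with fibered corners}, arXiv:2206.07262.

\bibitem{MPS} J.~Manschot, B.~Pioline, and A.~Sen, \emph{A fixed point formula for the index of multi-centered $N=2$ black holes}, J. High Energy Phys. (2011), no.~5, 057.

\bibitem{MS} N.~Manton and B.~Schroers, \emph{Bundles over moduli spaces and the quantisation of BPS monopoles}, Ann. Physics \textbf{225} (1993), 290--338.

\bibitem{MRV} G.~Moore, A.~Royston, and D.~Van den Bleeken, \emph{$L^2$-kernels of Dirac-type operators on monopole moduli spaces}, arXiv:1512.08923.

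\bibitem{Nak} H.~Nakajima, \emph{Monopoles and Nahm's equations}, Einstein metrics and Yang--Mills connections (Sanda, 1990), Dekker, 1993, pp.~193--211.

\bibitem{Nit} N.~Nitsure, \emph{Cohomology of the moduli of parabolic vector bundles}, Proc. Indian Acad. Sci. Math. Sci. \textbf{95} (1986), 61--77.

\bibitem{SS} G.~Segal and A.~Selby, \emph{The cohomology of the space of magnetic monopoles}, Comm. Math. Phys. \textbf{177} (1996), 775--787.

\bibitem{SW} N.~Seiberg and E.~Witten, \emph{Monopoles, duality and chiral symmetry breaking in $N=2$ supersymmetric QCD}, Nuclear Phys. B \textbf{431} (1994), 484--550.

\bibitem{Sen} A.~Sen, \emph{Dyon-monopole bound states, self-dual harmonic forms on the multi-monopole moduli space, and $SL(2,\bbZ)$ invariance in string theory}, Phys. Lett. B \textbf{329} (1994), 217--221.

\bibitem{SSZ} S.~Sethi, M.~Stern, and E.~Zaslow, \emph{Monopole and dyon bound states in $N=2$ supersymmetric Yang--Mills theories}, Nuclear Phys. B \textbf{457} (1995), 484--510.

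\bibitem{Sim} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

\bibitem{Ver} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyper-K\"ahler manifold}, J. Algebraic Geom. \textbf{5} (1996), 633--669.

\bibitem{Wit} E.~Witten, \emph{Holomorphic Morse inequalities}, Algebraic and differential topology---global differential geometry, Teubner-Texte Math., vol.~70, 1984, pp.~318--333.

\end{thebibliography}

\end{document}
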